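\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\dfn}[1]{{\bf #1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\DP}{\mathcal{D}_{\mathcal{P}}}
\newcommand{\AP}{\mathcal{A}_{\mathcal{P}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\title[Degree bounds and the local lifting property]{Degree bounds in noncommutative Positivstellens\"atze and the local lifting property}
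\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Noncommutative Positivstellensatz, degree bound, noncommutative rational function, local lifting property, product of free groups}
\subjclass[2020]{Primary 13J30, 46L06, 46L07; Secondary 47A63, 90C22}

\begin{document}

\begin{abstract}
We prove that the Positivstellensatz on a bounded noncommutative semialgebraic set has degree bounds, independent of the size of the matrix coefficients, exactly when the $C^*$-algebra of the set has the local lifting property. For two commuting families of observables there are no such bounds, even for linear polynomials with a fixed positive lower bound. The same example shows that $C^*(\F_2\times\F_2)$ fails the local lifting property, which answers a question of Ozawa. In the other direction, on every contractible set satisfying a constraint qualification, convex or not, nonnegativity on matrices is certified to accuracy $\eps$ in degree $O(\log(1/\eps))$. This rate is optimal.
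\end{abstract}
\maketitle

\section{Introduction}

This paper is about the size of sums of squares certificates for noncommutative inequalities. On a convex set, the degree of a certificate is controlled by the degree of the function being certified, however large its matrix coefficients are. Helton, Klep and McCullough \cite{HKM} proved this for polynomials. It was carried over to rational expressions by Pascoe \cite{Pas} and Vol\v{c}i\v{c} \cite{Vol}, and to operator coefficients in \cite{JKM,JKV}. On a general bounded set, strictly positive polynomials \cite{HM} and rational expressions \cite{Pas} still have certificates. As Pascoe points out, those theorems give no control on their complexity.

We determine when such control exists. The answer is Kirchberg's local lifting property (Theorem \ref{criterion}). We then decide the case of two commuting families of observables, the setting of the hierarchy for quantum correlations \cite{NPA}. There is no degree bound (Theorem \ref{bell}), and no tensor product of $C^*(\F_2)$ with itself has the local lifting property (Theorem \ref{nollp}). Finally, we show that under a constraint qualification any degree bound improves to a logarithmic one, and that contractibility is enough to produce it (Theorem \ref{log}).

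A \dfn{matricial polynomial} is a finite sum $q=\sum_w q_w w$, where $w$ runs over words in noncommuting self-adjoint letters $x_1,\ldots,x_d$ and the $q_w$ are complex matrices of a common size. We put
$$q(X)=\sum_w q_w\otimes w(X),\qquad |q|=\sum_w\|q_w\|.$$

Throughout, $\cP$ is a finite collection of self-adjoint matricial polynomials. We assume it is \dfn{Archimedean}, meaning that for each $i$ it contains $C_i-x_i^2$ for some real $C_i$. We write $P$ for the direct sum of its members and $\ell=\deg P$, and we fix $R\geq1$ with $R^2\geq C_i$ for all $i$. Let $\DP$ consist of the tuples $X$ of bounded self-adjoint operators on a separable, possibly finite dimensional, Hilbert space such that $P(X)\geq0$. We assume $\DP$ is nonempty. The \dfn{$C^*$-algebra of $\cP$}, written $\AP$, is the Hausdorff completion of the free algebra in the seminorm $\sup_{X\in\DP}\|f(X)\|$. Its unital representations on separable spaces are the points of $\DP$.

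Let $Q_k$ be the set of matricial polynomials with a \dfn{certificate of degree $k$}, that is, an expression as a finite sum
\begin{equation}\label{sos}
\sum_i s_i^*s_i+\sum_j r_j^*p_jr_j,\qquad p_j\in\cP,
\end{equation}
with $\deg s_i\le k$ and $2\deg r_j+\deg p_j\le2k$. We write $T>0$ when $T$ is positive and invertible. We will use the following theorem repeatedly.

\begin{theorem}[Helton, McCullough \cite{HM}]\label{HM}
If a self-adjoint matricial polynomial $q$ satisfies $q>0$ on $\DP$, then $q\in Q_k$ for some $k$.
\end{theorem}

\section{The uniform Positivstellensatz}

We say $\cP$ \dfn{has degree bounds} if for all $\nu\in\mathbb N$ and $\eps>0$ there is $k$ such that
$$\deg q\le\nu,\quad |q|\le1,\quad q\geq0\text{ on }\DP\quad\Longrightarrow\quad q+\eps\in Q_k$$
for self-adjoint matricial polynomials $q$ of every size. For a single size such a $k$ exists by compactness. The issue is whether, as in the convex case, one $k$ serves for all sizes.

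We abbreviate unital completely positive to ucp. A unital $C^*$-algebra $\mathcal A$ has the \dfn{local lifting property}, or \dfn{LLP}, if the restriction of any ucp map $\mathcal A\to\mathcal B/\mathcal J$ to any finite dimensional operator system in $\mathcal A$ lifts to a ucp map into $\mathcal B$. Kirchberg proved that this holds if and only if the minimal and maximal norms agree on $B(\ell^2)\otimes\mathcal A$; see \cite{Kir} or \cite[Chapter 13]{BO}.

\begin{theorem}\label{criterion}
The collection $\cP$ has degree bounds if and only if $\AP$ has the LLP.
\end{theorem}

A \dfn{partial solution of depth $D$} is a tuple $X$ of bounded self-adjoint operators on a separable Hilbert space $H$, together with closed subspaces $H_0\subseteq\cdots\subseteq H_D$, such that $X_iH_j\subseteq H_{j+1}$ for $j<D$ and the compression of $P(X)$ to $H_D$ is positive. Here and below, subspaces and operators are amplified to match matrix coefficients. Polynomials of degree at most $k$ carry $H_{D-k}$ into $H_D$. Hence, for $k\le D$,
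\begin{equation}\label{sound}
g\in Q_k\quad\Longrightarrow\quad\text{the compression of $g(X)$ to $H_{D-k}$ is positive.}
\end{equation}
We call a partial solution \dfn{standard} if $\dim H<\infty$ and $X_i^2\le C_i$ for all $i$. The first lemma is the usual truncated GNS construction.

\begin{lemma}\label{gns}
Let $q$ be self-adjoint of size $m$, and let $k>\max(\ell,\deg q)$. If $q+\eps\notin Q_k$, there are a standard partial solution $X$ of depth $k-\ell-1$, with $\dim H\le m(d+1)^k$, and a unit vector $\xi\in\C^m\otimes H_0$ such that $\langle q(X)\xi,\xi\rangle\le-\eps$.
\end{lemma}

\begin{proof}
For a word $w$ of length $j\le k$, a telescoping sum gives $R^{2j}-w^*w\in Q_k$. Also $s^*s+t^*t\pm(s^*t+t^*s)\in Q_k$ when $s$ and $t$ have degree at most $k$. So, among self-adjoint $m\times m$ polynomials of degree at most $2k$, the identity is an interior point of $Q_k$. Separation gives a hermitian linear functional $\lambda$, nonnegative on the $m\times m$ members of $Q_k$, with $\lambda(1)=1$ and $\lambda(q)\le-\eps$.

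Give the $1\times m$ polynomials of degree at most $k$ the form $\langle s,t\rangle=\lambda(t^*s)$, and divide by its null space. Let $H_j$ be the image of those of degree at most $j$. Since $C_i-x_i^2\in\cP$, left multiplication by $x_i$ is a well defined map $H_{k-1}\to H_k$ of norm at most $\sqrt{C_i}$. Let $X_i$ be its compression to $H=H_{k-1}$. It is self-adjoint.

If $p\in\cP$ and $r$ is a column of such rows, of degree at most $k-\ell-1$, then $\langle p(X)[r],[r]\rangle=\lambda(r^*pr)\geq0$. Finally, $\xi=\sum_{a=1}^m e_a\otimes[e_a^*]$ is a unit vector with $\langle q(X)\xi,\xi\rangle=\lambda(q)$.
\end{proof}

\begin{lemma}\label{approx}
Suppose $\AP$ has the LLP, and let $\nu\in\mathbb N$ and $\delta>0$. There is $k_0$ with the following property. For every standard partial solution $X$ of depth $D\geq k_0$, there is $Y\in\DP$ on a space $\cK\supseteq H$ such that
$$\|\Pi(w(Y)-w(X))\Pi\|\le\delta$$
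for all words $w$ of length at most $\nu$, where $\Pi$ projects onto $H_{D-k_0}$.
\end{lemma}

\begin{proof}
Let $\mathcal U$ be the $C^*$-algebra of the collection $\{C_i-x_i^2\}$, so that $\AP$ is a quotient of $\mathcal U$. Let $\mathcal S\subseteq\AP$ be the span of the words of length at most $\nu$, and let $\phi:\mathcal S\to\mathcal U$ be a ucp lift of the inclusion. For each such word choose a polynomial $f_w$ with $\|f_w-\phi(w)\|_{\mathcal U}<\delta/2$. Then $\|f_w-w\|_{\AP}<\delta/2$. By Theorem \ref{HM} there is $k_0$ such that
$$\delta^2/4-(f_w-w)^*(f_w-w)\in Q_{k_0}$$
for all these words. By \eqref{sound}, $\|(f_w(X)-w(X))\Pi\|\le\delta/2$.

Since $X$ is standard, it defines a representation $\pi_X$ of $\mathcal U$. Extend $\pi_X\circ\phi$ to a ucp map on $\AP$ by Arveson's theorem. Its Stinespring dilation is a point $Y\in\DP$ such that $w(Y)$ compresses to $\pi_X(\phi(w))$ on $H$. This compression is within $\delta/2$ of $f_w(X)$.
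\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Suppose $\AP$ has the LLP. Take $k_0$ from Lemma \ref{approx} with $\delta=\eps/2$, and put $k=k_0+\ell+\nu+1$. If $\deg q\le\nu$, $|q|\le1$ and $q+\eps\notin Q_k$, the two lemmas give $Y\in\DP$ and a unit vector $\xi$ with $\langle q(Y)\xi,\xi\rangle\le-\eps/2$. So $\cP$ has degree bounds.

Conversely, suppose $\cP$ has degree bounds. Let $q$ be a self-adjoint polynomial with coefficients in $B(\ell^2)$ which is positive in $B(\ell^2)\otimes_{\min}\AP$. We show that it is positive in $B(\ell^2)\otimes_{\max}\AP$. Applied to $q=\|t\|_{\min}^2-t^*t$, this shows that the two norms agree on polynomials $t$, and the LLP follows from Kirchberg's theorem.

Scale so that $|q|\le1$, and fix $\eps>0$. Let $q_m$ be obtained by compressing the coefficients to their upper left $m\times m$ corners. There is one $k$ such that $q_m+\eps\in Q_k$ for all $m$.

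For $p\in\cP\cup\{1\}$, consider the matrix algebra indexed by the pairs $(w,a)$, where $w$ is a word with $2\deg w+\deg p\le2k$ and $a$ is a row index of $p$. Let $\mathcal F$ be the direct sum of these algebras. Define $\gamma:\mathcal F\to\AP$ by sending the matrix unit at $((v,a),(w,b))$ to $v^*p_{ab}w$. Its Choi matrices are positive, so $\gamma$ is completely positive. Collecting the coefficients in \eqref{sos} gives
$$q_m+\eps=(\id\otimes\gamma)(G_m)\ \text{ in }M_m(\AP),\qquad 0\le G_m\in M_m(\mathcal F).$$

We may take the $G_m$ uniformly bounded. Let $\omega$ be a faithful state on $\AP$, and let $e$ be the support projection of $\omega\circ\gamma$. Then $\gamma(1-e)=0$, so $\gamma=\gamma(e\,\cdot\,e)$, and we may assume $G_m\in M_m(e\mathcal Fe)$. On $e\mathcal Fe$ the functional $\omega\circ\gamma$ dominates $\mu\operatorname{Tr}$ for some $\mu>0$. Hence
$$\mu\,(\id\otimes\operatorname{Tr})(G_m)\le(\id\otimes\omega)(q_m+\eps).$$
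Since $\mathcal F$ is finite dimensional, this bounds $\|G_m\|$ independently of $m$.

A weak-$*$ cluster point $G\geq0$ of the $G_m$ in $B(\ell^2)\otimes\mathcal F$ satisfies $q+\eps=(\id\otimes\gamma)(G)$. This element is positive in the maximal tensor product, because $\gamma$ is completely positive. Now let $\eps\to0$.
\end{proof}

In particular, the existence of degree bounds depends only on $\AP$. It is unaffected by adjoining finitely many inverses as new variables, which is how rational expressions are treated in \cite{Pas}. The criterion is related to Kavruk's duality between lifting and exactness \cite{Kav} and to the matrix range characterization of lifting by Passer and Paulsen \cite{PP}. The passage from sums of squares to tensor norms is in the spirit of \cite{Oza13}.

\section{The bipartite Positivstellensatz}

Consider eight letters $x_0,\ldots,x_3,y_0,\ldots,y_3$ and the \dfn{bipartite collection}
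\begin{equation}\label{bip}
\cP=\{\pm(1-x_a^2),\ \pm(1-y_b^2),\ \pm\sqrt{-1}\,(x_ay_b-y_bx_a):0\le a,b\le3\}.
\end{equation}
Positivity for commuting families is undecidable in several senses \cite{MSZ,Lin}. In those results the number of variables, the degree or the required precision is unbounded. Here all three are fixed.

\begin{theorem}\label{bell}
Let $\cP$ be the collection \eqref{bip}. There is $c>0$ such that, for infinitely many $n$, some self-adjoint matricial polynomial $q_n$ of degree one satisfies
$$|q_n|\le1,\qquad q_n\geq c\text{ on }\DP,\qquad q_n\notin Q_k\text{ whenever }2^k<cn.$$
In particular, $\cP$ does not have degree bounds.
\end{theorem}

The full $C^*$-algebra $C^*(\F_2)$ of the free group is the basic example with the LLP. Ozawa asked whether $C^*(\F_2\times\F_2)=C^*(\F_2)\otimes_{\max}C^*(\F_2)$ also has it; see \cite{Oza04,Pis}. Ioana, Spaas and Wiersma \cite{ISW} disproved the LLP for many groups, but their method needs relative property (T). Ioana \cite{Ioa} showed that $\F_2\times\F_2$ is not flexibly Hilbert--Schmidt stable. That result concerns dilations to spaces of nearly the same dimension, whereas the LLP allows arbitrary dilations. We know of no earlier solution to Ozawa's question.

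\begin{theorem}\label{nollp}
For every $C^*$-norm $\alpha$, the algebra $C^*(\F_2)\otimes_\alpha C^*(\F_2)$ fails the LLP. So does $C^*(\Gamma)$ for every discrete group $\Gamma$ containing $\F_2\times\F_2$. Moreover, the semigroup $\operatorname{Ext}(C^*(\F_2\times\F_2))$ is not a group.
\end{theorem}

Both theorems come from one example. Take a family of $3$-regular bipartite graphs with a uniform spectral gap and an unbounded number $n$ of vertices, for instance from \cite{MSS}. By K\"onig's theorem, the edges of each graph split into three perfect matchings. We view these as involutions $\sigma_1,\sigma_2,\sigma_3$ of $\{1,\ldots,n\}$. Write $\Ex$ for the uniform average over the indices shown. The spectral gap gives a constant $\kappa$, independent of $n$, such that every Hilbert space valued function $f$ satisfies
\begin{equation}\label{gap}
\Ex_{i,l}\|f(l)-f(i)\|^2\le\kappa\sum_{a=1}^3\Ex_i\|f(\sigma_ai)-f(i)\|^2.
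\end{equation}

Let $\mathcal E=(\C^2)^{\otimes n}$. Let $S_i$ and $T_i$ act on the $i$-th factor as $\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Thus $S_i$ and $T_j$ commute for $i\neq j$ and anticommute for $i=j$. On $\cG_n=\C^n\otimes\C^n\otimes\mathcal E$ define, for $a=1,2,3$,
\begin{align*}
A_0(e_i\otimes e_j\otimes v)&=e_i\otimes e_j\otimes S_iv,& A_a(e_i\otimes e_j\otimes v)&=e_{\sigma_ai}\otimes e_j\otimes v,\\
B_0(e_i\otimes e_j\otimes v)&=e_i\otimes e_j\otimes T_jv,& B_a(e_i\otimes e_j\otimes v)&=e_i\otimes e_{\sigma_aj}\otimes v.
\end{align*}
These are real symmetric involutions. Each $A_a$ commutes with each $B_b$, except that $A_0$ and $B_0$ anticommute on the summands with $i=j$. Those summands make up a fraction $1/n$ of the dimension. Nevertheless, no commuting families can imitate these matrices. We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm.

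\begin{proposition}\label{key}
There is $c_0\in(0,1)$, independent of $n$, with the following property. Let $X_0,\ldots,X_3,Y_0,\ldots,Y_3$ be unitaries on a Hilbert space $\cH$ with $X_aY_b=Y_bX_a$ for all $a,b$. Then every linear map $W:\cG_n\to\cH$ satisfies
$$\sum_{a=0}^3\Big(\|X_aW-WA_a\|_2^2+\|Y_aW-WB_a\|_2^2\Big)\geq c_0\|W\|_2^2.$$
\end{proposition}

We would like to move from an index $i$ to any other index $l$ using only the algebra of the $X_a$. Following a path in the graph would accumulate about $\log n$ errors. The next lemma, a form of Uhlmann's theorem \cite{Uhl}, combines with \eqref{gap} to make the move in one step.

\begin{lemma}\label{uhl}
Let $\cM$ be a von Neumann algebra on a Hilbert space $\mathcal L$. There is a map $\xi\mapsto\widehat\xi$ from $\mathcal L$ to a Hilbert space such that, for all $\xi,\zeta\in\mathcal L$:
\begin{enumerate}
\item $\|\widehat\xi-\widehat\zeta\|^2\le\|U\xi-\zeta\|\,(\|\xi\|+\|\zeta\|)$ for every unitary $U\in\cM$;
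\item there is a contraction $u\in\cM$ such that both $\|u\xi-\zeta\|$ and $\|u^*\zeta-\xi\|$ are at most $\|\widehat\xi-\widehat\zeta\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega_\xi$ be the functional $y\mapsto\langle y\xi,\xi\rangle$ on the commutant $\cM'$. In the standard form of $\cM'$ there is a unique vector $\widehat\xi$ in the natural positive cone which represents $\omega_\xi$, and the Powers--St\o rmer inequality
$$\|\widehat\xi-\widehat\zeta\|^2\le\|\omega_\xi-\omega_\zeta\|$$
holds \cite[Lemma 2.10]{Haa}. Since $\omega_{U\xi}=\omega_\xi$, this gives (1).

The rule $y\widehat\xi\mapsto y\xi$, extended by zero on the orthogonal complement, defines a partial isometry $V_\xi$ intertwining the two actions of $\cM'$. Hence $u=V_\zeta V_\xi^*$ lies in $\cM''=\cM$. We have $u\xi-\zeta=V_\zeta(\widehat\xi-\widehat\zeta)$ and $u^*\zeta-\xi=V_\xi(\widehat\zeta-\widehat\xi)$, which gives (2).
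\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Define $W_{ij}:\mathcal E\to\cH$ by $W_{ij}v=W(e_i\otimes e_j\otimes v)$. Normalize so that $\Ex_{i,j}\|W_{ij}\|_2^2=1$, and write the sum to be estimated as $\delta^2\|W\|_2^2$. Then, for $a=1,2,3$,
\begin{equation}\label{errors}
\Ex_{i,j}\|X_0W_{ij}-W_{ij}S_i\|_2^2\le\delta^2,\qquad
\Ex_{i,j}\|X_aW_{ij}-W_{\sigma_ai,j}\|_2^2\le\delta^2.
\end{equation}

Let $\cM$ be the von Neumann algebra generated by the $X_a$, so that the $Y_b$ lie in its commutant $\cM'$ in $B(\cH)$. Apply Lemma \ref{uhl} to $\cM$ acting by left multiplication on the Hilbert--Schmidt operators from $\mathcal E$ to $\cH$. Part (1), \eqref{errors} and the Cauchy--Schwarz inequality give
$$\Ex_{i,j}\|\widehat W_{\sigma_ai,j}-\widehat W_{ij}\|^2\le2\delta\qquad(a=1,2,3).$$
Applying \eqref{gap} for each $j$, we obtain
\begin{equation}\label{mixed}
\Ex_{i,j,l}\|\widehat W_{lj}-\widehat W_{ij}\|^2\le6\kappa\delta.
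\end{equation}

Fix $(i,j,l)$. Take $u\in\cM$ from part (2) with $\xi=W_{ij}$ and $\zeta=W_{lj}$, and put $X'=u^*X_0u$. This is a contraction in $\cM$, and
\begin{align*}
X'W_{ij}-W_{ij}S_l={}&u^*X_0(uW_{ij}-W_{lj})+u^*(X_0W_{lj}-W_{lj}S_l)\\
&+(u^*W_{lj}-W_{ij})S_l.
\end{align*}
Let $\alpha_{ijl}=\|X'W_{ij}-W_{ij}S_l\|_2$. By \eqref{errors} and \eqref{mixed},
$$\big(\Ex_{i,j,l}\,\alpha_{ijl}^2\big)^{1/2}\le2\sqrt{6\kappa\delta}+\delta.$$

Now repeat the argument with $\cM'$ in place of $\cM$, the $Y_b$ in place of the $X_a$, and the second index in place of the first. For each $(i,j,l)$ this gives a contraction $Y'\in\cM'$, and the numbers $\beta_{ijl}=\|Y'W_{ij}-W_{ij}T_l\|_2$ satisfy the same mean square bound.

It follows that
\begin{align*}
\|X'Y'W_{ij}-W_{ij}S_lT_l\|_2&\le\alpha_{ijl}+\beta_{ijl},\\
\|Y'X'W_{ij}-W_{ij}T_lS_l\|_2&\le\alpha_{ijl}+\beta_{ijl}.
\end{align*}
But $X'Y'=Y'X'$, while $S_lT_l=-T_lS_l$. Therefore $\|W_{ij}\|_2\le\alpha_{ijl}+\beta_{ijl}$. Taking mean squares gives $1\le4\sqrt{6\kappa\delta}+2\delta$, which bounds $\delta$ from below in terms of $\kappa$ alone.
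\end{proof}

\begin{proof}[Proof of Theorem \ref{bell}]
Put
$$q=\sum_{a=0}^3\big((1-A_ax_a)+(1-B_ay_a)\big).$$
Using the standard basis of $\cG_n$, identify $\cG_n\otimes\cH$ with the Hilbert--Schmidt operators $W:\cG_n\to\cH$. For any self-adjoint unitaries $X_a,Y_b$ on $\cH$, commuting or not,
\begin{equation}\label{form}
\langle q(X,Y)W,W\rangle=\frac12\sum_{a=0}^3\Big(\|X_aW-WA_a\|_2^2+\|Y_aW-WB_a\|_2^2\Big).
\end{equation}
So $q\geq c_0/2$ on $\DP$. Put $t=c_0/4$ and $q_n=(q-t)/16$. Then $|q_n|\le1$, and $q_n\geq t/16$ on $\DP$.

Suppose $q_n\in Q_k$. Let $\Pi$ be the projection of $\cG_n$ onto the summands $e_i\otimes e_j\otimes\mathcal E$ with $\dist(i,j)>k$ in the graph. The remaining summands make up a fraction $\theta\le3\cdot2^k/n$ of the dimension. A word of length at most $k$ in $A,B$ carries the range of $\Pi$ into the summands with $i\neq j$, where every member of $\cP$ vanishes at $(A,B)$. Evaluating the certificate at $(A,B)$ therefore gives
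$$\langle q(A,B)\Pi,\Pi\rangle\geq t\|\Pi\|_2^2.$$
Each of the eight commutators in \eqref{form} has norm at most $2\|1-\Pi\|_2$. So $16\theta\geq t(1-\theta)$, and hence $3\cdot2^k/n\geq t/(16+t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nollp}]
Let $\tr$ denote the normalized trace, and put $\|T\|_{\tr}=\tr(T^*T)^{1/2}$. Let $g_0,\ldots,g_3,h_0,\ldots,h_3$ be unitaries in any unital $C^*$-algebra, with $g_ah_b=h_bg_a$. We claim that every ucp map $\Phi$ from that algebra to $B(\cG_n)$ satisfies
\begin{equation}\label{far}
\sum_{a=0}^3\Big(\|\Phi(g_a)-A_a\|_{\tr}+\|\Phi(h_a)-B_a\|_{\tr}\Big)\geq c_0/2.
\end{equation}
Indeed, write $\Phi=W^*\pi(\cdot)W$ with $\pi$ a representation and $W$ an isometry. Then
$$\frac{\|\pi(g_a)W-WA_a\|_2^2}{\|W\|_2^2}=2\re\tr\big(A_a(A_a-\Phi(g_a))\big)\le2\|\Phi(g_a)-A_a\|_{\tr}.$$
The same holds for $h_a$, so \eqref{far} follows from Proposition \ref{key}.

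Let $\mathcal R$ be the quotient of $\prod_nB(\cG_n)$ by the sequences which tend to zero in $\|\cdot\|_{\tr}$ along a fixed free ultrafilter. The limit of the traces is a faithful trace $\tau$ on $\mathcal R$. The classes of $A_a$ and $B_b$ commute in $\mathcal R$. So we have a $*$-homomorphism
$$\rho:C^*(\F_4)\otimes_{\max}C^*(\F_4)\to\mathcal R$$
sending the free generators $g_a$ and $h_b$ of the two factors to those classes.

If $S$ is a product of some $S_i$ and $T$ is a product of some $T_j$, then $\tr(ST)=\tr(S)\tr(T)$. This is because $S$ is diagonal, while $T$ is either the identity or has zero diagonal. Summing over the diagonal blocks of $\cG_n$ gives
$$\tr\big(v(A)w(B)\big)=\tr\big(v(A)\big)\tr\big(w(B)\big)$$
for all words $v,w$. Thus $\tau\circ\rho$ is a product state, and it factors through the minimal tensor product. Since $\tau$ is faithful, so does $\rho$.

Regard $\F_4$ as a subgroup of index three in $\F_2$. The full $C^*$-algebra of a subgroup is the range of a conditional expectation. So we obtain a ucp map
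$$C^*(\F_2)\otimes_\alpha C^*(\F_2)\longrightarrow C^*(\F_4)\otimes_{\min}C^*(\F_4)\overset{\rho}{\longrightarrow}\mathcal R.$$
Suppose its restriction to the operator system generated by the $g_a$ and $h_b$ had a ucp lift. By Arveson's theorem, the coordinates of the lift would extend to ucp maps $\Phi_n$ into $B(\cG_n)$. The left side of \eqref{far} would then tend to zero along the ultrafilter, which is impossible. This proves the first assertion. The second follows because the LLP passes to the range of a conditional expectation.

For the last assertion, put $L=\frac12\log_2n$ and $\varphi(i,j)=\min(1,\dist(i,j)/L)$. Replace $A_0$ by the unitary $A_0'$ which acts on $e_i\otimes e_j\otimes\mathcal E$ as
$$\exp\Big(\tfrac{\pi}{2}\sqrt{-1}\,\varphi(i,j)(1-S_i)\Big).$$
This is the identity when $i=j$, and it is $S_i$ when $\dist(i,j)\geq L$. Hence $A_0'$ commutes with $B_0$, its commutators with $B_1,B_2,B_3$ have operator norm at most $\pi/L$, and $\|A_0'-A_0\|_{\tr}\to0$. Taking direct sums over $n$ gives a $*$-homomorphism $\rho'$ from $C^*(\F_4\times\F_4)$ to the Calkin algebra of $\bigoplus_n\cG_n$. It has no ucp lift, since the compressions of a lift to $\cG_n$ would violate \eqref{far} for large $n$.

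Induce $\rho'$ to $\F_2\times\F_2$, in which the subgroup has index nine, and add a trivial essential extension. The result is an essential extension whose restriction to the subgroup has $\rho'$ as a corner. So it has no ucp lift either. Invertible extensions have ucp lifts \cite{Arv}, so this one is not invertible.
\end{proof}

Several ingredients have been used before. Testing the LLP on almost representations is the strategy of \cite{ISW}. Ioana \cite{Ioa} uses expanders to encode many almost commuting unitaries in a few. Uhlmann's theorem is used to produce local operations for independently chosen questions in the theory of entangled games \cite{JPY}. In Proposition \ref{key} it is applied in the standard form, which is what allows $\cH$ and $\cM$ to be arbitrary.

\section{The logarithmic rational Positivstellensatz}

The collection \eqref{bip} consists of equations, so its constraints cannot be made strict. We now turn to constraints which can. We call $\cP$ \dfn{regular} if there are a tuple $h$ of self-adjoint polynomials and a number $K>0$ such that
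\begin{equation}\label{reg}
P'(X)[h(X)]+KP(X)>0\quad\text{on }\DP,
\end{equation}
where $P'(X)[V]=\frac{d}{dt}P(X+tV)|_{t=0}$. This says that the vector field $h$ points inward along the boundary. It is a noncommutative Mangasarian--Fromovitz condition. We call $\DP$ \dfn{contractible} if there is a norm continuous path $F_s$, $0\le s\le1$, of self-adjoint $d$-tuples in $\AP$ such that $P(F_s)\geq0$, $F_1=x$ and $F_0$ is a tuple of scalars.

For example, give each $x_i$ a weight $\alpha_i>0$, and suppose every member of $\cP$ is a positive constant minus a weighted homogeneous polynomial of positive degree. Then $\cP$ is regular with $h_i=-\alpha_ix_i$, and $\DP$ is contracted by $x_i\mapsto s^{\alpha_i}x_i$. This covers nonconvex constraints such as $x_1^2+x_2^4\le1$ and $\|x_1x_2-x_2x_1\|\le\theta$ with $\theta>0$.

\begin{theorem}\label{log}
Let $\cP$ be regular, and suppose that $\AP$ has the LLP or that $\DP$ is contractible. There is a constant $C$, depending only on $\cP$, with the following property. Let $q$ be a self-adjoint matricial polynomial of any size $m$ with $|q|\le1$, let $0<\eps\le1/2$, and let
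$$k\geq C\big(\deg q+\log(1/\eps)\big).$$
If $q\geq0$ on $\DP$, then $q+\eps\in Q_k$. In the contractible case, it suffices that $q\geq0$ at the matrix points of $\DP$ of size at most $m(d+1)^k$.
\end{theorem}

By Theorem \ref{criterion}, a regular collection therefore has either logarithmic degree bounds or none at all.

We need some notation for a partial solution $X$ of depth $D$. Put $H_{-1}=0$ and $H_{D+1}=H$. Let $N$ be the operator equal to $j$ on $H_j\ominus H_{j-1}$, and write $T_{jl}$ for the corresponding blocks of an operator $T$. We say $T$ has \dfn{bandwidth $b$} if $T_{jl}=0$ for $|j-l|>b$. In that case
\begin{equation}\label{band}
\|T\|\le(2b+1)\max_{j,l}\|T_{jl}\|.
\end{equation}
The $X_i$ are self-adjoint, so they have bandwidth one. A polynomial of degree $b$ in $X$ therefore has bandwidth $b$.

The proof has two steps. First we change a partial solution near its last level so that it is almost feasible. Then we make it feasible, by a correction that decays exponentially toward $H_0$.

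\begin{lemma}\label{near}
Suppose that $\AP$ has the LLP or that $\DP$ is contractible, and let $\tau>0$. There is $k_1$ with the following property. For every standard partial solution $X$ of depth $D\geq k_1$, there is a self-adjoint tuple $Z$ on a separable space $\cK\supseteq H$ which agrees with $X$ on $H_{D-k_1}$ and satisfies $P(Z)\geq-\tau$. In the contractible case one can take $\cK=H$.
\end{lemma}

\begin{proof}
Suppose $\AP$ has the LLP. Take $k_0$ and $Y$ from Lemma \ref{approx}, with $\nu=2$ and $\delta$ small. Let $\Pi$ now project onto $H_{D-k_0-1}$. For a unit vector $\zeta$ in its range,
$$\|(Y_i-X_i)\zeta\|^2=\langle(Y_i^2-X_i^2)\zeta,\zeta\rangle-2\re\langle(Y_i-X_i)\zeta,X_i\zeta\rangle\le(1+2R)\delta.$$
Put $\Delta_i=(X_i-Y_i)\Pi$ and $Z_i=Y_i+\Delta_i+\Delta_i^*(1-\Pi)$. Then $Z_i$ is self-adjoint, $Z_i\Pi=X_i\Pi$, and $\|Z_i-Y_i\|\le2\sqrt{(1+2R)\delta}$. Since $P(Y)\geq0$, we get $P(Z)\geq-\tau$ when $\delta$ is small enough.

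Suppose instead that $\DP$ is contractible. Approximate the contraction by a piecewise linear path $F_s$ of self-adjoint polynomial tuples with the same endpoints, so closely that $G_s=P\circ F_s$ satisfies $G_s+\tau/2>0$ on $\DP$ for all $s$. Let $b$ bound the degrees of the $F_s$. The implied constants below depend only on $\cP$ and this path.

Let $J$ and $L$ be large integers. Choose continuous functions $\psi_0,\ldots,\psi_J\geq0$ on $[0,1]$ with $\sum_a\psi_a^2=1$ and $\psi_a(s)=0$ for $|s-a/J|\geq1/J$. By Theorem \ref{HM} there is $k_0$ with $G_{a/J}+\tau/2\in Q_{k_0}$ for all $a$. Let $s(\cdot)$ be the continuous function which equals $1$ up to $D-k_0-L$, equals $0$ from $D-k_0$ on, and is affine in between. Define the tuple $Z$ by its blocks,
$$Z_{jl}=F_{s((j+l)/2)}(X)_{jl}.$$
It is self-adjoint, has bandwidth $b$, and agrees with $X$ on $H_{D-k_0-L-b}$. The block $P(Z)_{jl}$ involves only blocks of $Z$ whose indices are within $b\ell$ of $j$. Hence
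$$P(Z)_{jl}=G_{s(j)}(X)_{jl}+O(1/L).$$

Compare this with
$$T=\sum_{a=0}^J\psi_a(s(N))\,G_{a/J}(X)\,\psi_a(s(N)).$$
For $a\geq1$ the range of $\psi_a(s(N))$ lies in $H_{D-k_0}$, and $G_0$ is a positive semidefinite constant. So $T\geq-\tau/2$ by \eqref{sound}. Also
$$T_{jl}=G_{s(j)}(X)_{jl}+O(1/J)+o(1),$$
where the last term tends to zero as $L\to\infty$ with $J$ fixed, uniformly in $X$, $j$ and $l$. Both $P(Z)$ and $T$ have bandwidth $b\ell$. By \eqref{band}, choosing first $J$ and then $L$ large gives $\|P(Z)-T\|\le\tau/2$. Take $k_1=k_0+L+b$.
\end{proof}

\begin{lemma}\label{repair}
Let $\cP$ be regular. There are $\tau,\eta,C'>0$ with the following property. If $Z$ is a partial solution of depth $D$ and $P(Z)\geq-\tau$, then there is $\widetilde Z\in\DP$ on the same space such that
$$\|(\widetilde Z_i-Z_i)|_{H_j}\|\le C'e^{-\eta(D-j)}\qquad(0\le j\le D).$$
\end{lemma}

\begin{proof}
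A faithful representation of $\AP$ is a point of $\DP$, so the inequality \eqref{reg} is uniform. After scaling $h$ and $K$, Theorem \ref{HM} gives a certificate for $P'[h]+KP-2$. Tuples with $P(Z)\geq-1$ are uniformly bounded. Evaluating the certificate on them, we find $\tau_0\in(0,1]$ such that
\begin{equation}\label{inward}
P(Z)\geq-\tau_0\quad\Longrightarrow\quad P'(Z)[h(Z)]+KP(Z)\geq1.
\end{equation}
We will choose $\tau\le\tau_0$, numbers $\eta,t\in(0,1]$ with $tK\le1/2$, and an integer $L$. Implied constants depend only on $\cP$, $h$ and $K$.

Write $\Lambda=P(Z)$, which has bandwidth $\ell$. If $f_1,f_2$ are real functions with $f_1^2+f_2^2=1$, then
\begin{equation}\label{ims}
\Big(\Lambda-\sum_{a=1}^2f_a(N)\Lambda f_a(N)\Big)_{jl}=\frac12\sum_{a=1}^2\big(f_a(j)-f_a(l)\big)^2\Lambda_{jl}.
\end{equation}
Put $D'=D-L-\ell$, $\varphi(j)=\min(1,e^{\eta(j-D')})$ and $E=\varphi(N)$.

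First take $f_1=\cos\vartheta$ and $f_2=\sin\vartheta$. Here $\vartheta$ equals $0$ up to $D-L$, equals $\pi/2$ from $D$ on, and is affine in between. The range of $f_1(N)$ lies in $H_D$, so $f_1(N)\Lambda f_1(N)\geq0$. Also $f_2(N)\Lambda f_2(N)\geq-\tau E^2$. The difference in \eqref{ims} has norm $O(L^{-2})$, and it is supported where $N\geq D'$, on which $E=1$. Therefore
\begin{equation}\label{step1}
\Lambda\geq-\big(\tau+O(L^{-2})\big)E^2.
\end{equation}

Next take $f_1=\sqrt{tK}\,\varphi$ and $f_2=(1-f_1^2)^{1/2}$. For $|j-l|\le\ell$,
$$\big(f_2(j)-f_2(l)\big)^2\le\big(f_1(j)-f_1(l)\big)^2=O(t\eta^2)\,\varphi(j)\varphi(l).$$
So the difference in \eqref{ims} has the form $E\,\Theta\,E$ with $\|\Theta\|=O(t\eta^2)$. Estimating $f_2(N)\Lambda f_2(N)$ by \eqref{step1}, we get
\begin{equation}\label{step2}
\Lambda\geq tKE\Lambda E-\big(\tau+O(L^{-2}+t\eta^2)\big)E^2.
\end{equation}

Now put $\widetilde Z_i=Z_i+tEh_i(Z)E$. For a word $w$ of length at most $\ell$, \eqref{band} gives $\|E^{\pm1}w(Z)E^{\mp1}-w(Z)\|=O(\eta)$. Expand $P(\widetilde Z)$ in powers of $t$. In each term of positive order, move the leftmost and rightmost factors $E$ to the outside. This yields
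$$P(\widetilde Z)=\Lambda+tE\,P'(Z)[h(Z)]\,E+E\,\Theta'E,\qquad\|\Theta'\|=O(t\eta+t^2).$$
By \eqref{inward} and \eqref{step2},
$$P(\widetilde Z)\geq\big(t-\tau-O(L^{-2}+t\eta+t^2)\big)E^2.$$
Choose $\eta$ and $t$ small, and then $\tau$ small and $L$ large. The right side is then nonnegative. Finally, $\|E|_{H_j}\|\le e^{\eta(j-D')}$, which gives the stated estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{log}]
Take $\tau,\eta,C'$ from Lemma \ref{repair}, and then $k_1$ from Lemma \ref{near}. Put $\nu=\deg q$ and $D=k-2\ell-k_1-1$. If $C$ is large, then $D\geq\nu$.

Suppose $q+\eps\notin Q_k$. Take $X$ and $\xi$ from Lemma \ref{gns}, and then $Z$ from Lemma \ref{near}. Since $Z$ agrees with $X$ on $H_{D+\ell}$, it is a partial solution of depth $D$ with the same subspaces. Let $\widetilde Z\in\DP$ be given by Lemma \ref{repair}.

For a word $w$ of length at most $\nu$, the difference $w(\widetilde Z)-w(X)$ on $H_0$ is a sum of at most $\nu$ terms $w_1(\widetilde Z)(\widetilde Z_i-X_i)w_2(X)$. In each of them $w_2(X)H_0\subseteq H_\nu$. Since $|q|\le1$,
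$$\langle q(\widetilde Z)\xi,\xi\rangle\le-\eps+\nu R^{\nu}C'e^{-\eta(D-\nu)}.$$
For a suitable $C$ the right side is negative, a contradiction. In the contractible case $\widetilde Z$ acts on $H$, which has dimension at most $m(d+1)^k$.
\end{proof}

A \dfn{rational expression} is built from the letters and scalars by sums, products and inverses. As in \cite{Pas}, we write $\equiv$ when two matricial rational expressions agree wherever both are defined.

\begin{corollary}
Let $\cP$ be as in Theorem \ref{log}. Let $q\equiv q^*$ be a matricial rational expression which is defined and nonnegative on $\DP$. There are a constant $C_q$ and a matricial rational expression $b$, defined on $\DP$, such that for $0<\eps\le1/2$,
$$q+\eps\equiv\sum_i s_i^*s_i+\sum_j r_j^*p_jr_j,\qquad p_j\in\cP.$$
Here each $s_i$ and $r_j$ has the form $f+gb$, where $f$ and $g$ are matricial polynomials of degree at most $C_q\log(1/\eps)$.
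\end{corollary}

\begin{proof}
Implied constants may depend on $q$. Evaluation at a faithful representation shows that $q$ is defined in $\AP$. By \cite{HMS}, we can write $q\equiv u^*M^{-1}v$, where $u,v$ are constant matrices and $M$ is an affine pencil which is invertible wherever $q$ is defined. Scale so that $M^*M\le1$ on $\DP$. Put $T=1-M^*M$, and choose $\theta<1$ larger than the norm of $T$ over $\AP$. Put $b=(M^*M)^{-1}M^*v$, so that $Mb\equiv v$. Since $M^*M>0$, successive Schur complements write $b$ as a rational expression defined on $\DP$.

For $J\geq1$ we have $q\equiv q_J+a^*b$, where
$$q_J=\sum_{j<J}u^*T^jM^*v,\qquad a=T^Ju.$$
The polynomial $\re q_J$ has degree at most $2J$, satisfies $|\re q_J|\le e^{O(J)}$, and is at least $-O(\theta^J)$ on $\DP$. By Theorem \ref{log}, $\re q_J+O(\theta^J)$ has a certificate of degree $O(J)$.

For the remainder, Theorem \ref{HM} gives certificates for $\theta^2-T^2$ and for $C_0M^*M-1$, with $C_0$ large. Telescoping the first gives a certificate of degree $O(J)$ for $\theta^{2J}-T^{2J}$. Conjugating the second by $b$, as in \cite{Pas}, gives a certificate for $C_0v^*v-b^*b$. With $s=\theta^{-J/2}a+\theta^{J/2}b$,
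\begin{multline*}
2\re(a^*b)+\theta^J(u^*u+C_0v^*v)\\
\equiv s^*s+\theta^{-J}u^*(\theta^{2J}-T^{2J})u+\theta^J(C_0v^*v-b^*b).
\end{multline*}
Adding the two certificates gives one for $q+O(\theta^J)$. Take $J$ proportional to $\log(1/\eps)$.
\end{proof}

The logarithm in Theorem \ref{log} cannot be improved. Put $z=x_1+\sqrt{-1}\,x_2$, $y=x_3$, $p=y-\frac18z^*yz$, and
$$\cP=\{1-x_1^2,\ 1-x_2^2,\ 1-y^2,\ p\}.$$
On $\DP$ we have $\|z\|\le2$, so $y\geq8^{-j}(z^*)^jyz^j\geq-2^{-j}$ for all $j$. Thus $y\geq0$. The collection is regular with $h=(-x_1,-x_2,\frac12-y)$ and $K=2$, since
$$p'[h]=\tfrac12(1-\tfrac18z^*z)-p+\tfrac14z^*yz\geq\tfrac14-p.$$
The set is contracted by moving $y$ linearly to $\frac12$ and then $z$ to $0$. Now let $z$ be the unilateral shift on the basis $e_0,e_1,\ldots$, and let $ye_j=-\min(1,8^{j-k})e_j$. The first three constraints hold, and $p$ vanishes on $e_0,\ldots,e_{k-1}$. Evaluating a certificate at $e_0$ shows that $y+\eps\in Q_k$ forces $\eps\geq8^{-k}$.

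The slowly varying cutoff in Lemma \ref{near} goes back to Voiculescu's proof that quasidiagonality is a homotopy invariant \cite{Voi}. Loring and Shulman \cite{LS} used such cutoffs to lift homogeneous norm relations, which gives the LLP and density of matrix points for those relations. Coudron and Vidick \cite{CV} used them to round the hierarchy of \cite{NPA} to approximately commuting operators. Identity \eqref{ims} is the IMS localization formula from the theory of Schr\"odinger operators. We do not estimate how the constant in Theorem \ref{log} depends on $\cP$.

\end{document}
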